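\documentclass[12pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\cb}{\operatorname{cb}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Discrete nonlinear H\"older--Brascamp--Lieb inequalities:\\ linear structure or a power saving}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-0.7in}

\begin{abstract}
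We determine when the exponents supplied by the rank conditions in a discrete polynomial H\"older--Brascamp--Lieb inequality can be improved. Either all of them can be lowered by a fixed proportion, or the maps are simultaneously linear and critical along some submanifold, in which case no such improvement is possible. Nothing is assumed about the position of the finite sets. A special case is an Elekes--Szab\'o theorem, in every dimension, without a general position hypothesis.
\end{abstract}

\section{Introduction}

Fix polynomial maps $P_j:\R^n\to\R^{n_j}$ and weights $c_j>0$, for $1\leq j\leq m$. Suppose that a count of dimensions predicts the inequality
\begin{equation}\label{ineq:hbl}
\#\Omega\lesssim\prod_{j=1}^m(\#P_j(\Omega))^{c_j}
\end{equation}
for finite sets $\Omega$. When can the weights be lowered?

For linear maps this is understood. By~\cite{BCCT,CDKSY}, the inequality is governed by the \emph{rank conditions} $\dim V\leq\sum_jc_j\dim(P_jV)$, and a nonzero subspace $V$ giving equality prevents any improvement. Johnsrude~\cite{J} asked which weights are admissible for nonlinear maps and $\Omega\subseteq\Z^n$. He proved~\eqref{ineq:hbl} on residue classes $a+p\Z^n$, provided that the derivatives $dP_j(a)$ are surjective and satisfy the rank conditions and the scaling condition $n=\sum_jc_jn_j$. These are the weights of the linearized problem. He points out that nonlinear maps may obey stronger, ``smoothing'' inequalities, and he leaves the study of extremizers open. We characterize the real data for which smoothing occurs.

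We take $\Omega$ inside a semialgebraic set $X\subseteq\R^n$, so that degenerate points can be removed. Our standing hypothesis is the \emph{dimension condition}
\begin{equation}\label{ineq:dim}
\dim W\leq\sum_{j=1}^mc_j\dim P_j(W),\qquad\forall\,W\subseteq X\text{ nonempty and semialgebraic}.
\end{equation}
Its algebraic version was proposed as a hypothesis for~\eqref{ineq:hbl} by Slavov~\cite{Sl}. It holds whenever the derivatives satisfy the rank conditions at each point of $X$, as one sees by applying them to a tangent space of a top-dimensional stratum of $W$.

\begin{definition}[Linear piece]
A \emph{linear piece} of dimension $k\geq1$ in $X$ consists of a nonempty open set $U\subseteq\R^k$, surjective linear maps $L_j:\R^k\to\R^{k_j}$, and real-analytic embeddings $\phi:U\to\R^n$ and $\psi_j:L_j(U)\to\R^{n_j}$, such that
\begin{equation*}
\phi(U)\subseteq X,\qquad P_j\circ\phi=\psi_j\circ L_j\quad\forall j.
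\end{equation*}
The piece is \emph{critical} if $k=\sum_jc_jk_j$.
\end{definition}

\begin{theorem}[Main theorem]\label{thm:main}
There is an $\eta\in(0,1)$, depending only on $n$, the $n_j$ and the $c_j$, such that whenever~\eqref{ineq:dim} holds, exactly one of the following is true.
\begin{enumerate}[label=(\roman*)]
\item For all finite $\Omega\subseteq X$, with a constant depending on $X$ and the $P_j$,
\begin{equation}\label{ineq:saving}
\#\Omega\lesssim\prod_{j=1}^m(\#P_j(\Omega))^{(1-\eta)c_j}.
\end{equation}
\item $X$ contains a critical linear piece.
\end{enumerate}
In case (ii) there are finite sets $\Omega\subseteq X$ with $\#\Omega\to\infty$ and $\prod_j(\#P_j(\Omega))^{c_j}\leq(\#\Omega)^{1+o(1)}$.
\end{theorem}

In particular, if the hypotheses of~\cite{J} hold with strict rank conditions over $\C$, then its inequality improves by a power unless the maps are linear in suitable local coordinates (Corollary~\ref{cor:integers}). We do not find the optimal exponents in case (i), and the proof gives no numerical value for $\eta$. The sets in case (ii) consist of real points, so further savings may be available over $\Z$.

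With three maps and weights $2/3$, the theorem becomes the following.

\begin{theorem}[Elekes--Szab\'o without general position]\label{thm:ES}
Let $V\subseteq\R^{n_1}\times\R^{n_2}\times\R^{n_3}$ be semialgebraic, and suppose that its projection to any two factors has finite fibers. For some $\eta=\eta(n_1,n_2,n_3)>0$, exactly one of the following is true.
\begin{enumerate}[label=(\roman*)]
\item $\#\big(V\cap(A_1\times A_2\times A_3)\big)\lesssim N^{2-\eta}$ for all sets $A_j\subseteq\R^{n_j}$ of at most $N$ points.
\item There are embedded analytic arcs $\gamma_j$ with $(\gamma_1(s),\gamma_2(t),\gamma_3(s+t))\in V$ for all small $s,t\in\R$.
\end{enumerate}
\end{theorem}

Complex varieties are included, by identifying $\C$ with $\R^2$.

\subsection{Discussion of the approach}

The closest earlier work concerns the problem of Elekes and R\'onyai~\cite{ER}. Elekes and Szab\'o~\cite{ES} showed that a ternary algebraic relation admits a power saving unless it comes from a group; see also~\cite{RSZ}. Bays and Breuillard~\cite{BB} treated any number of factors, and Chernikov, Peterzil and Starchenko~\cite{CPS} treated o-minimal relations. When the factors have dimension greater than one, these theorems require \emph{general position}: each $A_j$ must have very few points on every proper subvariety. A product grid never qualifies. Bays, Dobrowolski and Zou~\cite{BDZ} weakened the hypothesis when the relation is already a group law.

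Without general position the whole relation need not come from a group. An example from~\cite{BB} is the operation
\begin{equation*}
(x_1,x_2)*(y_1,y_2)=(x_1+y_1,\;x_2+y_2+x_1^2y_1^2),
\end{equation*}
which nearly preserves the integer box with sides $N$ and $N^4$. It does contain a group law, obtained by freezing $x_1$ and $y_1$. This is why our criterion asks for a linear \emph{piece}.

We use the coarse dimension of Hrushovski~\cite{H}. We also follow~\cite{H,BB} in deriving a modular lattice from incidence geometry, and linear structure from the lattice. Three additional arguments are needed.
\begin{enumerate}
\item A filtration of Harder--Narasimhan type passes to a subvariety on which there are at most $N^k$ points on any $k$-dimensional variety. This property, familiar from the Larsen--Pink inequality~\cite{HW}, replaces general position.
\item The resulting incidence graphs may contain large complete bipartite subgraphs, so the incidence bound used in~\cite{ES,BB} does not apply. We count alternating paths, in the spirit of Christ~\cite{C}, inside one cell of a polynomial partition. The choice of a minimal counterexample is modeled on arguments for one-based theories; see~\cite{P}.
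\item The lattice need not be generated by its atoms. We show that the join of the atoms plays the role of a critical subspace. It must therefore be everything in a minimal example.
\end{enumerate}
Linear coordinates are then obtained from a variant of the Chern connection of a three-web~\cite{Ch}.

\subsection{Intermediate results}

A sequence of finite sets gives rise to a point $y$ of an ultrapower. Over a set $C$ of parameters, this point has a coarse dimension $\delta(y/C)$, which is a normalized logarithmic count, and a transcendence degree $\td(y/C)$. We call $y$ \emph{tame} if $\delta\leq\td$ over every larger parameter set. A list of tame tuples is \emph{balanced} if $\delta=\td$ for their concatenation. Section~\ref{sec:dim} gives the precise definitions. The central step is the following.

\begin{theorem}[Modularity]\label{thm:modular}
If $(y,z)$ is balanced over $C$, then there is a tame tuple $e$, algebraic over $Cy$ and over $Cz$, such that $y$ and $z$ are algebraically independent over $Ce$.
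\end{theorem}

Informally, a real algebraic incidence relation whose point counts match its dimensions is generically a union of disjoint complete bipartite graphs. The points and lines of a finite projective plane show that this is false in positive characteristic.

\subsection{Overview of the remainder of the manuscript}
\begin{itemize}
\item Section~\ref{sec:dim} sets up the two dimensions and the calculus of balanced lists.
\item Section~\ref{sec:nec} shows that a critical linear piece prevents a power saving.
\item Section~\ref{sec:extract} extracts a balanced list from near-extremizers.
\item Section~\ref{sec:modular} proves Theorem~\ref{thm:modular}.
\item Section~\ref{sec:atoms} splits a minimal example into atoms.
\item Section~\ref{sec:linear} constructs linear coordinates and proves Theorem~\ref{thm:main}.
\item Section~\ref{sec:app} gives the applications, including Theorem~\ref{thm:ES}.
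\end{itemize}

\section{Coarse dimension and transcendence degree}\label{sec:dim}

\subsection{The two dimensions}

Consider the structure formed by the ordered field $\R$ and the hereditarily finite sets built from it, with membership and cardinality. Take its ultrapower by a nonprincipal ultrafilter on $\N$. Let $R$ be the resulting real closed field, and fix an infinite integer $N\in R$. A \emph{parameter set} is a countable subset of the ultrapower that contains $N$ and the coefficients defining $X$ and the $P_j$. Unions and concatenations are written by juxtaposition. A \emph{copy of $x$ over $C$} is a tuple with the same type as $x$ over $C$.

For a definable set $A$, let $\delta(A)$ be the standard part of $\log\#A/\log N$, or $\infty$ if $A$ is not pseudofinite. Put
\begin{equation*}
\delta(x/C)=\inf\{\delta(A):x\in A,\ A\text{ is definable over }C\}.
\end{equation*}
Cardinalities are definable in our structure, so $\delta$ is continuous in the sense of~\cite{H}, and the following hold; see~\cite[\S2]{H} and~\cite[\S2]{BB}.
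\begin{enumerate}[label=(D\arabic*)]
\item $\delta(x/C)$ decreases as $C$ grows, and $\delta(xy/C)=\delta(x/C)+\delta(y/Cx)$.
\item Every nonempty $C$-definable set $A$ contains an $x$ with $\delta(x/C)=\delta(A)$.
\item Given $x$, $C$ and $D$, there is a copy $x'$ of $x$ over $C$ with $\delta(x'/CD)=\delta(x/C)$. We say that $x'$ is \emph{free from} $D$.
\end{enumerate}
The ultrapower is $\aleph_1$-saturated. Hence any statement about the dimensions of $x$ over all $D\supseteq C$ passes to the copies of $x$ over $C$.

Let $\acl(C)$ be the algebraic closure in $R$ of the field $\Q(C\cap R)$. Its elements are definable over $C$. For a tuple $x$ from $R$, let $\td(x/C)$ be its transcendence degree over $\acl(C)$. This also satisfies (D1), and $\td(x/C)=0$ implies $\delta(x/C)=0$. We write $y\perp_Cz$ if $\td(y/Cz)=\td(y/C)$.

\subsection{Canonical bases}

The \emph{locus} of $y$ over $Cz$ is the smallest variety defined over $\acl(Cz)$ that contains $y$. It is absolutely irreducible, of dimension $\td(y/Cz)$. Adjoin its field of definition to $\acl(C)$, and let $\cb(y/z)$ be a transcendence basis of the result over $\acl(C)$. This \emph{canonical base} has the following properties.
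\begin{enumerate}[label=(C\arabic*)]
\item The tuple $e=\cb(y/z)$ lies in $\acl(Cz)$, and $y\perp_{Ce}z$. It is unchanged when $y$ is replaced by a copy over $Cz$.
\item If $D\supseteq C$, $y\perp_{Cz}D$ and $y\perp_Dz$, then $\cb(y/z)\in\acl(D)$.
\end{enumerate}
For (C2), note that the loci of $y$ over $Cz$, $Dz$ and $D$ coincide.

Call $(y,z)$ \emph{modular} over $C$ if $y\perp_{Ce}z$ for some $e\in\acl(Cy)\cap\acl(Cz)$. By (C1) and (C2), this is equivalent to $\cb(y/z)\in\acl(Cy)$.

\subsection{A second limit}

We need certain suprema over parameter sets to be attained, and we want $\eta$ to be uniform. Both are arranged by one more limit. Suppose that for each $\nu\in\N$ we have data $X_\nu,P_{j,\nu}$ and an infinite integer $N_\nu$, with $n,n_j,c_j$ fixed. Fix a nonprincipal ultrafilter on the indices $\nu$.

From now on, a tuple is a sequence $x=(x_\nu)$ of tuples of fixed length, and a parameter set is a sequence $C=(C_\nu)$. We define $\delta(x/C)$ and $\td(x/C)$ as the limits of $\delta(x_\nu/C_\nu)$ and $\td(x_\nu/C_\nu)$. Assertions about types, membership and algebraicity mean that they hold for almost all $\nu$. Since $\td$ is a bounded integer, it equals its limit for almost all $\nu$.

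The properties above are inherited, and we gain one more.
\begin{enumerate}[label=(D4)]
\item If some $D\supseteq C$ has $\td(x/D)=k$, then the supremum of $\delta(x/D)$ over all such $D$ is attained.
\end{enumerate}
Indeed, one chooses $D_\nu$ within $1/\nu$ of the supremum at index $\nu$. We are also free to multiply $\delta$ by a positive constant.

\subsection{Balanced lists}

\begin{definition}[Tame and balanced]
A tuple $x$ from $R$ is \emph{tame} over $C$ if $\delta(x/D)\leq\td(x/D)$ for all $D\supseteq C$. A finite list of tame tuples is \emph{balanced} over $C$ if its concatenation $x$ satisfies $\delta(x/C)=\td(x/C)$.
\end{definition}

Tameness passes to larger parameter sets, to copies, and to interalgebraic tuples. By additivity it also passes to concatenations.

\begin{lemma}[Operations on balanced lists]\label{lem:ops}
Consider a list that is balanced over $C$, with concatenation $x$. Let $y$ and $z$ be concatenations of sublists.
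\begin{enumerate}[label=(\alph*)]
\item $\delta(y/Cz)=\td(y/Cz)$. Thus every sublist is balanced over $Cz$.
\item If $y'$ is a copy of $y$ over $Cz$ that is free from $x$, then $y'\perp_{Cz}x$, and the list remains balanced when $y'$ is appended.
\item If $w\in\acl(Cx)$ and $\delta(w/C)\leq\td(w/C)$, then $w$ is tame, and the list remains balanced when $w$ is appended.
\item $\cb(y/z)$ is tame.
\end{enumerate}
\end{lemma}
\begin{proof}
(a): In the sum $\delta(x/C)=\delta(z/C)+\delta(y/Cz)+\delta(x/Cyz)$, each term is at most the corresponding transcendence degree. The totals agree, so each term agrees.

(b): We have $\td(y/Cz)=\delta(y'/Cx)\leq\td(y'/Cx)\leq\td(y/Cz)$, so equality holds throughout.

(c): The hypothesis gives $\delta(x/Cw)\geq\td(x/Cw)$. Given $D\supseteq C$, let $x'$ be a copy of $x$ over $Cw$ that is free from $D$. Then $\delta(x'/Dw)\geq\td(x/Cw)\geq\td(x'/Dw)$. Since $x'$ is tame and $w\in\acl(Cx')$,
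\begin{equation*}
\delta(w/D)=\delta(x'/D)-\delta(x'/Dw)\leq\td(x'/D)-\td(x'/Dw)=\td(w/D).
\end{equation*}

(d): Put $e=\cb(y/z)$ and $s=\td(z/C)+1$. Let $\bar y=(y_1,\ldots,y_s)$ consist of copies of $y$ over $Cz$, each free from the earlier ones. By (b), $y_{i+1}\perp_{Cz}y_1\cdots y_i$. The integer $\td(z/Cy_1\cdots y_i)$ cannot decrease $s$ times, so $y_{i+1}\perp_{Cy_1\cdots y_i}z$ for some $i<s$. Hence $e\in\acl(C\bar y)$, by (C1) and (C2). Moreover
\begin{equation*}
\delta(\bar y/Ce)\geq\delta(\bar y/Cz)=s\td(y/Cz)\geq\td(\bar y/Ce).
\end{equation*}
Subtracting this from $\delta(\bar y/C)\leq\td(\bar y/C)$ gives $\delta(e/C)\leq\td(e/C)$. Now apply (c).
\end{proof}

\section{Power savings: a necessary condition}\label{sec:nec}

The following construction is of the kind used in~\cite{ES,BB}.

\begin{proposition}[Critical linear pieces are extremal]\label{prop:nec}
If $X$ contains a critical linear piece, then there are finite sets $\Omega\subseteq X$ with $\#\Omega\to\infty$ and $\prod_j(\#P_j(\Omega))^{c_j}\leq(\#\Omega)^{1+o(1)}$.
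\end{proposition}
\begin{proof}
We may assume $0\in U$. Let $F$ be the field generated by the entries of the $L_j$. Choose a transcendence basis $t=(t_1,\ldots,t_e)$ of $F$, and a basis $\beta_1,\ldots,\beta_f$ of $F$ over $\Q(t)$. Let $A(s)$ be the set of sums $\sum_i\beta_ig_i(t)$, where each $g_i$ has degree less than $s$ in each variable and integer coefficients of absolute value at most $2^s$. Then $\#A(s)=(2^{s+1}+1)^{fs^e}$.

Clearing denominators, we find a nonzero $q\in\Z[t]$ and an $s_0$ such that
\begin{equation*}
qL_j\big(A(s)^k\big)\subseteq A(s+s_0)^{k_j}\qquad\forall j,s.
\end{equation*}
Take $\Omega=\phi(\varepsilon A(s)^k)$, with $\varepsilon>0$ so small that this is defined. Then $\#\Omega=(\#A(s))^k$, and criticality gives $\prod_j(\#P_j(\Omega))^{c_j}\leq(\#A(s+s_0))^k$. Finally, $\log\#A(s+s_0)/\log\#A(s)\to1$ as $s\to\infty$.
\end{proof}

\section{Near-extremizers: reduction to balanced lists}\label{sec:extract}

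From here through Section~\ref{sec:linear}, all the data $X_\nu,P_{j,\nu}$ satisfy~\eqref{ineq:dim}. For $a\in X(R)$ and $b_j=P_j(a)$, it follows that
\begin{equation}\label{ineq:td}
\td(a/C)\leq\sum_jc_j\td(b_j/C)\qquad\text{for every }C.
\end{equation}
To see this, let $W$ be the set of points of $X(R)$ on the locus of $a$ over $C$. Then $\dim W\geq\td(a/C)$ and $\dim P_j(W)\leq\td(b_j/C)$. Dimension is definable in semialgebraic families~\cite{BCR}, so~\eqref{ineq:dim} transfers from $\R$ to $R$ and applies to $W$.

\begin{definition}[Critical system]
A \emph{critical system} over $C$ is a balanced list $(a,b_1,\ldots,b_m)$ with $a\in X(R)$, $b_j=P_j(a)$, and $\td(a/C)=\sum_jc_j\td(b_j/C)>0$.
\end{definition}

\begin{proposition}[Critical systems exist]\label{prop:extract}
Suppose that, for each $\nu$, inequality~\eqref{ineq:saving} fails for the data $X_\nu,P_{j,\nu}$ with $\eta=1/\nu$. Then, for suitable $N_\nu$ and a suitable normalization of $\delta$, there is a critical system.
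\end{proposition}
\begin{proof}
For each $\nu$, let $\Omega_\nu$ be the ultraproduct of a sequence of sets violating~\eqref{ineq:saving} with larger and larger constants. Put $N_\nu=\#\Omega_\nu$. By (D2) we obtain $C_0$ and $a\in X(R)$ such that, with $b_j=P_j(a)$,
\begin{equation}\label{ineq:extremal}
1=\delta(a/C_0)\geq\sum_jc_j\delta(b_j/C_0).
\end{equation}

We construct parameter sets $C_0\subseteq C_1\subseteq\cdots\subseteq C_r$, stopping when $\td(a/C_r)=0$. Given $C_i$, let $\lambda_i\geq0$ be the minimum of
\begin{equation*}
\frac{\delta(a/C_i)-\delta(a/D)}{\td(a/C_i)-\td(a/D)}
\end{equation*}
over those $D\supseteq C_i$ for which the denominator is positive. It exists by (D4). Let $C_{i+1}$ be a minimizer with $\td(a/C_{i+1})$ as small as possible. Then $\lambda_{i+1}>\lambda_i$, since otherwise $C_{i+2}$ would have been chosen in place of $C_{i+1}$.

We claim that, for $b=b_j$,
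\begin{equation}\label{ineq:slope}
\delta(b/C_i)-\delta(b/C_{i+1})\geq\lambda_i\big(\td(b/C_i)-\td(b/C_{i+1})\big).
\end{equation}
Let $a'$ be a copy of $a$ over $C_ib$ that is free from $C_{i+1}$. Then
\begin{equation*}
\delta(a'/C_{i+1})=\delta(b/C_{i+1})+\delta(a/C_ib),\qquad\td(a'/C_{i+1})\leq\td(b/C_{i+1})+\td(a/C_ib).
\end{equation*}
So, in passing from $C_i$ to $C_{i+1}$, the tuple $a'$ loses the same coarse dimension as $b$, and at least as much transcendence degree. The definition of $\lambda_i$ applies to $a'$ and gives~\eqref{ineq:slope}.

With $a$ in place of $b$, \eqref{ineq:slope} is an equality. Summing by parts, with $\lambda_{-1}=0$, we obtain
\begin{equation*}
\sum_jc_j\delta(b_j/C_0)-\delta(a/C_0)\geq\sum_{i=0}^{r-1}(\lambda_i-\lambda_{i-1})\Big(\sum_jc_j\td(b_j/C_i)-\td(a/C_i)\Big).
\end{equation*}
The left side is at most $0$ by~\eqref{ineq:extremal}. Each term on the right is nonnegative by~\eqref{ineq:td}. Thus every term vanishes, and equality holds in~\eqref{ineq:slope} for all $i$ and $j$.

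Put $C=C_{r-1}$ and $\lambda=\lambda_{r-1}$. We have $\lambda>0$ because $\delta(a/C_0)=1$, and hence $\lambda>\lambda_{r-2}$ even when $r=1$. Therefore $\td(a/C)=\sum_jc_j\td(b_j/C)$. Now divide $\delta$ by $\lambda$. The equalities for $i=r-1$ become $\delta(a/C)=\td(a/C)$ and $\delta(b_j/C)=\td(b_j/C)$. The minimality of $\lambda$ says that $a$ is tame over $C$. The $b_j$ are tame by Lemma~\ref{lem:ops}(c).
\end{proof}

\section{Modularity of balanced pairs}\label{sec:modular}

In subsection~\ref{subsec:cell} we localize a balanced pair to a cell. In subsection~\ref{subsec:paths} we count paths in that cell.

\subsection{Localizing to a cell}\label{subsec:cell}

We use the following two results; see~\cite[Theorem 4.1]{GK} and~\cite[Theorem A.2]{ST}.

\begin{theorem}[Polynomial partitioning]\label{thm:GK}
Given $k$ and $E$, there is a constant $M$ such that the following hold for every $\Delta\geq1$.
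\begin{enumerate}[label=(\alph*)]
\item For each finite $A\subseteq\R^k$ there is a nonzero polynomial $f$ of degree at most $\Delta$ such that each component of $\{f\neq0\}$ contains at most $M\Delta^{-k}\#A$ points of $A$.
\item Let $\deg f\leq\Delta$. The real points of a variety of dimension $l\leq k$, defined by at most $E$ polynomials of degree at most $E$, meet at most $M\Delta^l$ components of $\{f\neq0\}$.
\end{enumerate}
\end{theorem}

\begin{lemma}[Passing to a cell]\label{lem:cell}
Let $(y,z)$ be balanced over $C$, with $y\in R^k$ and $\td(y/C)=k\geq1$. Put $l=\td(y/Cz)$, and let $0<\rho<1/k$. There are $C'\supseteq C$ and a copy $(y',z')$ of $(y,z)$ over $C$ such that
\begin{equation*}
\delta(y'/C')\leq(1-\rho)k,\qquad\delta(y'/C'z')\geq(1-\rho)l,\qquad\delta(z'/C'y')=\td(z/Cy).
\end{equation*}
\end{lemma}
\begin{proof}
We make the construction at each index $\nu$, with errors $o(1)$ as $\nu\to\infty$. Choose a $C$-definable set $A\subseteq R^k$ that contains $y$ and has $\delta(A)\leq k+o(1)$. Choose $E$ bounding the number and degrees of equations for the locus of $y$ over $Cz$, and let $M\geq2$ be as in Theorem~\ref{thm:GK}. Take a standard integer $\Delta\geq M^\nu$, and an infinite integer $T$ for which an integer interval of length $\Delta^T$ has coarse dimension $\rho$. An interval of length $M^T$ then has coarse dimension $o(1)$.

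Build a tree with root $A$. To each node, which is a subset of $A$, attach a polynomial as in Theorem~\ref{thm:GK}(a). The children of the node are its nonempty intersections with the components of the complement of the zero set. Continue for $T$ generations, and call the nodes of the last generation \emph{cells}. By transfer, the tree is an element $t$ of the ultrapower. It has at most $2(M\Delta^k)^T$ nodes, and each cell has at most $(M\Delta^{-k})^T\#A$ points.

Let $(y',z')$ be a copy of $(y,z)$ over $C$ that is free from $t$. By additivity, adding $t$ to the parameters changes none of the coarse dimensions of $y'$ and $z'$ over $C$ or over each other.

Suppose that, for almost all $\nu$, the polynomial attached to some node $w$ vanishes at $y'$. Let $D$ consist of $C$, $t$, $w$ and the coefficients of that polynomial. Counting nodes gives $\delta(w/Ct)\leq k\rho$, so
\begin{equation*}
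\delta(y'/D)\geq k-k\rho>k-1\geq\td(y'/D).
\end{equation*}
This contradicts tameness. Thus $y'$ lies in a cell $w$, and we put $C'=Ctw$.

The size of a cell gives the first assertion. The locus of $y'$ over $Cz'$ meets at most $(M\Delta^l)^T$ cells, so $\delta(w/Ctz')\leq l\rho$. This gives the second assertion. The third holds because $w$ is definable from $t$ and $y'$.
\end{proof}

\subsection{Counting paths}\label{subsec:paths}

\begin{proof}[Proof of Theorem~\ref{thm:modular}]
By Lemma~\ref{lem:ops}(d), it suffices to show that every balanced pair is modular. Suppose not. Among all counterexamples $(y,z)$ over all parameter sets $C$, choose one with $k=\td(y/C)$ minimal, and then with $l=\td(y/Cz)$ minimal. Then $l\geq1$. We may assume $y\in R^k$.

\medskip\noindent\emph{Step 1: if $(y,z,w)$ is balanced over $C$, then $\td(y/Czw)\in\{0,l\}$.}
Suppose that $0<\td(y/Czw)<l$. By the minimality of $l$, the pair $(y,zw)$ is modular. So the tame tuple $e=\cb(y/zw)$ lies in $\acl(Cy)$, and $\td(e/C)=k-\td(y/Czw)<k$. By the minimality of $k$, the balanced pair $(e,z)$ is modular: $e\perp_{Cf}z$ for some $f\in\acl(Ce)\cap\acl(Cz)$. Since also $y\perp_{Ce}z$, we get $y\perp_{Cf}z$. Thus $(y,z)$ is modular, a contradiction.

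\medskip\noindent\emph{Step 2: a path of length $2k$ reaches a generic point.}
Form a \emph{path} $y_0,z_0,y_1,z_1,\ldots,y_k$ over $C$ as follows. Start with $(y_0,z_0)=(y,z)$. Let $y_{i+1}$ be a copy of $y_i$ over $Cz_i$, and let $z_{i+1}$ be a copy of $z_i$ over $Cy_{i+1}$, each free from all earlier terms. Every pair $(y_i,z_i)$ or $(y_{i+1},z_i)$ is then a copy of $(y,z)$. The whole list is balanced, by Lemma~\ref{lem:ops}(b).

Let $\mu$ be either $\delta$ or $\td$, and omit $C$ from the notation. Expanding $\mu(y_iz_i/y_0)$ and $\mu(y_{i+1}z_i/y_0)$ in both orders gives
\begin{equation}\label{eq:path}
\mu(y_{i+1}/y_0)-\mu(y_i/y_0)=\big[\mu(z/y)-\mu(z_i/y_{i+1}y_0)\big]+\big[\mu(y/z)-\mu(y_i/z_iy_0)\big].
\end{equation}
Both brackets are nonnegative. For $\mu=\td$, call them $u_i$ and $v_i$. By Step 1, $v_i\in\{0,l\}$.

Suppose that $v_i=0$. Then $y_0\perp_{Cz_i}y_i$, while $y_0\perp_{Cy_i}z_i$ by construction. By (C2), the tame tuple $f=\cb(y_0/y_i)$ lies in $\acl(Cy_i)\cap\acl(Cz_i)$. So $(y_i,z_i)$ is balanced and not modular over $Cf$. The minimality of $k$ forces $\td(f/C)=0$, that is, $\td(y_i/Cy_0)=k$. Thus $\td(y_i/Cy_0)$ increases strictly with $i$ until it reaches $k$, and
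\begin{equation}\label{eq:sum}
\sum_{i<k}(u_i+v_i)=k.
\end{equation}

\medskip\noindent\emph{Step 3: the same path inside a cell.}
Take $\rho$, $C'$ and $(y',z')$ as in Lemma~\ref{lem:cell}. Form a path $y_0',z_0',\ldots,y_k'$ over $C'$, starting from $(y',z')$. Each new term $z_i'$ has coarse dimension $\td(z/Cy)$ over $C'$ and the earlier terms. Each new term $y_i'$ has coarse dimension at least $(1-\rho)l>l-1$. By tameness, every new term is therefore algebraically independent of the earlier ones over $C$ and its immediate predecessor.

It follows that the two paths have the same transcendence degrees over $C$. Indeed, corresponding consecutive pairs have the same type over $C$, so their real closures are canonically isomorphic. Each such real closure is linearly disjoint from the compositum of the earlier ones, over the real closure of the shared term, because it is an algebraically independent regular extension. Hence these isomorphisms glue to an isomorphism of the composita.

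Now apply~\eqref{eq:path} to the second path, with $\mu=\delta$ and base $C'$. By Lemma~\ref{lem:cell} and tameness, the first bracket is at least $u_i$. The second bracket is at least $(1-\rho)v_i$. This is trivial if $v_i=0$. If $v_i=l$, then $y_i'$ is algebraic over $Cz_i'y_0'$, and the bracket equals $\delta(y'/C'z')$. Summing and using~\eqref{eq:sum}, we find
\begin{equation*}
(1-\rho)k\geq\delta(y_k'/C'y_0')\geq\sum_{i<k}\big(u_i+(1-\rho)v_i\big)=(1-\rho)k+\rho\sum_{i<k}u_i.
\end{equation*}
Hence $u_0=0$, which means $y_0\perp_{Cy_1}z_0$. We also have $y_0\perp_{Cz_0}y_1$. By (C1) and (C2), $\cb(y_1/z_0)=\cb(y_0/z_0)$ lies in $\acl(Cy_1)$. So $(y_1,z_0)$ is modular. As it is a copy of $(y,z)$, this is a contradiction.
\end{proof}

\section{Splitting a critical system into atoms}\label{sec:atoms}

Suppose that a critical system exists. Fix one, $(a,b_1,\ldots,b_m)$ over $C$, with $\td(a/C)$ minimal among all critical systems over all parameter sets.

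Let $\mathcal L$ be the set of tame tuples in $\acl(Ca)$, taken up to interalgebraicity over $C$. Order it by $y\leq z$ if $y\in\acl(Cz)$, and write $|y|=\td(y/C)$. The join $y\vee z$ is the concatenation. By Theorem~\ref{thm:modular} and Lemma~\ref{lem:ops}(d), $\cb(y/z)$ is a meet $y\wedge z$, and
\begin{equation*}
|y\vee z|+|y\wedge z|=|y|+|z|.
\end{equation*}
Thus $\mathcal L$ is a modular lattice of finite length, with least element $0$ and greatest element $a$.

For $y\in\mathcal L$, put
\begin{equation}\label{eq:kappa}
\kappa(y)=\sum_jc_j\td(b_j/Cy)-\td(a/Cy)=|y|-\sum_jc_j|b_j\wedge y|.
\end{equation}
We have $\kappa(y)\geq0$ by~\eqref{ineq:td}. Our list is balanced over $Cy$, so minimality gives
\begin{equation}\label{ineq:strict}
\kappa(y)>0\qquad\text{for }0<y<a.
\end{equation}

\begin{lemma}[Supermodular functions]\label{lem:super}
Let $g:\mathcal L\to\Z$ be nondecreasing, and suppose that $g(y\vee z)+g(y\wedge z)\geq g(y)+g(z)$ for all $y,z$. Then
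\begin{equation*}
\sum_jc_j\big(g(b_j)-g(0)\big)\leq g(a)-g(0).
\end{equation*}
\end{lemma}
\begin{proof}
Choose $0=y_0<y_1<\cdots<y_r=a$ so that $y_{i+1}$ maximizes $(g(y)-g(y_i))/(|y|-|y_i|)$ over $y>y_i$. Call the maximum $\tau_i$, and put $\tau_r=0$. Then $\tau_0\geq\tau_1\geq\cdots\geq\tau_r$. For $b\in\mathcal L$,
\begin{equation*}
g(b\wedge y_{i+1})-g(b\wedge y_i)\leq g\big((b\wedge y_{i+1})\vee y_i\big)-g(y_i)\leq\tau_i\big(|b\wedge y_{i+1}|-|b\wedge y_i|\big).
\end{equation*}
Summing by parts gives $g(b)-g(0)\leq\sum_{i<r}(\tau_i-\tau_{i+1})|b\wedge y_{i+1}|$, with equality when $b=a$. The result follows because $\sum_jc_j|b_j\wedge y_{i+1}|\leq|y_{i+1}|$, by~\eqref{eq:kappa}.
\end{proof}

We recall some facts about a modular lattice of finite length~\cite{Bi}. An interval $[y,w]$ is complemented if and only if $w$ is a join of elements covering $y$, and if and only if $y$ is a meet of elements covered by $w$. Subintervals of a complemented interval are complemented. Finally, $[y\wedge w,w]\cong[y,y\vee w]$.

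\begin{proposition}[Splitting]\label{prop:split}
Every element of $\mathcal L$ is a join of algebraically independent atoms.
\end{proposition}
\begin{proof}
Let $\sigma(y)$ be the join of $y$ and all elements covering it. It is the largest $w$ for which $[y,w]$ is complemented. The map $\sigma$ is nondecreasing: if $y\leq z$ and $u$ covers $y$, then $u\vee z$ equals or covers $z$.

We claim that $\sigma(y)\wedge\sigma(z)\leq\sigma(y\wedge z)$. Put $w=\sigma(y)\wedge\sigma(z)$. The interval $[y\wedge w,w]\cong[y,y\vee w]$ is complemented, so $y\wedge w$ is a meet of elements covered by $w$. The same holds for $z\wedge w$, and hence for $y\wedge z=(y\wedge w)\wedge(z\wedge w)$. So $[y\wedge z,w]$ is complemented, which proves the claim.

It follows that $g(y)=|\sigma(y)|$ satisfies the hypotheses of Lemma~\ref{lem:super}. Let $s=\sigma(0)$ be the join of all atoms. Since $b_j\vee s\leq\sigma(b_j)$,
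\begin{equation*}
\sum_jc_j\td(b_j/Cs)\leq\sum_jc_j\big(g(b_j)-g(0)\big)\leq g(a)-g(0)=\td(a/Cs).
\end{equation*}
Thus $\kappa(s)\leq0$. As $s>0$, \eqref{ineq:strict} forces $s=a$. So $\mathcal L$ is complemented, and every element is a join of atoms. In a shortest such join, each atom has meet $0$ with the join of the others, and so is algebraically independent of them.
\end{proof}

\section{Power savings: a sufficient condition}\label{sec:linear}

In subsection~\ref{subsec:conn} we attach a connection to certain atoms. In subsection~\ref{subsec:coords} we integrate the connections and prove the main theorem.

\subsection{The connection on an atom}\label{subsec:conn}

Represent each atom $x$ by a tuple of $|x|$ algebraically independent elements of $R$. A \emph{triangle} is a triple $(x,y,z)$ of distinct atoms with $z\leq x\vee y$. Any two members of a triangle are independent, the third is algebraic over them, and $|x|=|y|=|z|$. So the notion is symmetric.

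Derivations extend uniquely to algebraic extensions in characteristic zero. We may therefore form the invertible matrix
\begin{equation*}
\alpha=\frac{\partial z}{\partial x}\Big|_{y\text{ fixed}},
\end{equation*}
which we regard as a function of $(x,z)$. Let $\partial_i$ denote differentiation in the $i$th coordinate of $x$, with $z$ and the other coordinates of $x$ fixed.

\begin{lemma}[The connection is intrinsic]\label{lem:conn}
The matrix $\theta_{x,i}=\alpha^{-1}\partial_i\alpha$ has entries in $\acl(Cx)$, and it is the same for all triangles $(x,y,z)$.
\end{lemma}
\begin{proof}
Consider a second triangle through $x$, possibly equal to the first. Let $(y',z')$ be a copy of its other two members over $Cx$, free from $yz$, and let $\alpha'$ be the corresponding matrix. Then $(x,y,z,y',z')$ is balanced, and $x,z,z'$ are algebraically independent.

The locus of $(z,z')$ over $Cyy'$ has dimension $|z|$. By the chain rule, its tangent space at $(z,z')$ is the graph of $\alpha'\alpha^{-1}$. By Theorem~\ref{thm:modular}, applied to the pair $(zz',yy')$, this locus is defined over $\acl(Czz')$. Hence the entries of $\alpha'\alpha^{-1}$ lie in $\acl(Czz')$.

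Differentiating in $x$ with $z$ and $z'$ fixed, we get $\partial_i(\alpha'\alpha^{-1})=0$. Equivalently,
\begin{equation*}
\alpha^{-1}\partial_i\alpha=(\alpha')^{-1}\partial_i\alpha'.
\end{equation*}
The left side is algebraic over $Cxz$ and the right side over $Cxz'$. By independence, both are algebraic over $Cx$. They are then definable over $Cx$, so the right side was not changed by passing to a copy.
\end{proof}

\subsection{Linear coordinates}\label{subsec:coords}

\begin{proposition}[Critical systems give linear pieces]\label{prop:linear}
If a critical system exists, then $X_\nu$ contains a critical linear piece for almost all $\nu$.
\end{proposition}
\begin{proof}
Take the minimal system of Section~\ref{sec:atoms}. By Proposition~\ref{prop:split}, we may write $a=x_1\vee\cdots\vee x_r$ in $\mathcal L$ with independent atoms $x_i$. Likewise each $b_j$ is interalgebraic with a concatenation $w_j$ of independent atoms.

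Every atom $y$ is reached from $x_1,\ldots,x_r$ by successive triangles. Indeed, let $i$ be least with $y\leq x_1\vee\cdots\vee x_i$. If $y\neq x_i$, then modularity shows that
\begin{equation*}
y'=(y\vee x_i)\wedge(x_1\vee\cdots\vee x_{i-1})
\end{equation*}
is an atom and that $(y',x_i,y)$ is a triangle. Now induct on $i$. Fix a finite list of atoms and triangles through which all the atoms of the $w_j$ are reached.

\medskip\noindent\emph{Passing to $\R$.}
Put $k=|a|$ and $s=(x_1,\ldots,x_r)\in R^k$. Each element of $\acl(Cs)$ is the value at $s$ of a smooth semialgebraic function defined over $\acl(C)$. Since $s$ is generic, each semialgebraic condition over $\acl(C)$ that holds at $s$ holds near $s$. On a ball about $s$ we therefore have semialgebraic maps of class $C^3$ with the following properties.
\begin{itemize}
\item The map $\phi$ giving $a$ is an immersion into $X$.
\item Each listed atom and each $w_j$ is a submersion, and $P_j\circ\phi$ is the composition of $w_j$ with an immersion.
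\item In each listed triangle, any two members together form a submersion, and the third is a function of those two.
\item For each ordering $(x,y,z)$ of a listed triangle, $\partial_i\alpha=\alpha\,\theta_{x,i}$, where $\theta_{x,i}$ is a function of $x$ alone that does not depend on the triangle.
\end{itemize}
The last property is Lemma~\ref{lem:conn}. Fix any $\nu$ for which all of this holds. The existence of such a ball and such maps, of the given complexity, is a first-order statement about ordered fields, with the coefficients of $X_\nu$ and the $P_{j,\nu}$ as parameters. By the Tarski--Seidenberg theorem it holds over $\R$. After shrinking the ball, the maps are real-analytic~\cite{BCR}. We shrink it further without comment.

\medskip\noindent\emph{Integrating.}
Let $x$ belong to a listed triangle. The equations $\partial_iB=B\theta_{x,i}$ have an invertible solution $B_x(x)$, namely $\alpha(\cdot,z_0)$ for a fixed value $z_0$. Choose one solution for each such atom, and define the vector of one-forms $\omega_x=B_x\,dx$.

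Consider a listed triangle $(x,y,z)$. The matrix $\alpha B_x^{-1}$ is independent of $x$. Since $\alpha^{-1}$ is the matrix attached to the ordering $(z,y,x)$, the matrix $\alpha^{-1}B_z^{-1}$ is independent of $z$. Hence $M=B_z\alpha B_x^{-1}$ is independent of both variables, and so is constant. Exchanging $x$ and $y$ gives a second constant matrix $M'$, and the chain rule yields
\begin{equation}\label{eq:forms}
\omega_z=M\omega_x+M'\omega_y.
\end{equation}

Use $(x,y)$ as coordinates, and evaluate the exterior derivative of~\eqref{eq:forms} on one vector in the $x$-directions and one in the $y$-directions. The right side vanishes. These two vectors map to an arbitrary pair of tangent vectors in the $z$-space, so $d\omega_z=0$. By symmetry, all the forms are closed. Thus $\omega_x=du_x$ for an analytic coordinate system $u_x$ on the $x$-space, and in every listed triangle
\begin{equation*}
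u_z=Mu_x+M'u_y+\text{constant}.
\end{equation*}
For an atom $x$ in no listed triangle, put $u_x=x$.

Now $u=(u_{x_1},\ldots,u_{x_r})$ is a coordinate system on the ball. Following the triangles, we see that $u_y$ is an affine function of $u$ for each listed atom $y$. In these coordinates each $w_j$ is therefore an affine surjection onto $\R^{|b_j|}$. Hence $P_j\circ\phi=\psi_j\circ L_j$, where $L_j$ is linear of rank $|b_j|$, and $\phi,\psi_j$ are analytic embeddings. This linear piece is critical, because $|a|=\sum_jc_j|b_j|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:nec} gives the last assertion, and shows that (i) and (ii) are incompatible. Suppose that for no $\eta$ does one of them always hold. Then for each $\nu\geq2$ there are data satisfying~\eqref{ineq:dim}, with no critical linear piece, for which~\eqref{ineq:saving} fails with $\eta=1/\nu$. Proposition~\ref{prop:extract} produces a critical system. Proposition~\ref{prop:linear} then gives a critical linear piece for almost all $\nu$, a contradiction.
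\end{proof}

\section{Applications}\label{sec:app}

We first return to the setting of~\cite{J}, whose Lebesgue exponents are $q_j=1/c_j$.

\begin{corollary}[Smoothing over the integers]\label{cor:integers}
Suppose that the $P_j$ have integer coefficients and $n=\sum_jc_jn_j$. Let $a\in\Z^n$ be a point at which each $dP_j(a)$ is surjective and
\begin{equation}\label{ineq:simple}
\dim V<\sum_jc_j\dim\big(dP_j(a)V\big),\qquad\forall\,0\neq V\subsetneq\C^n.
\end{equation}
Suppose that $\R^n$ contains no linear piece of dimension $n$. Then there is an integer polynomial $h$ with $h(a)\neq0$ such that, with $r_j=q_j/(1-\eta/2)>q_j$,
\begin{equation*}
\sum_{x\in\Z^n,\ h(x)\neq0}\ \prod_{j=1}^m|f_j(P_j(x))|\lesssim\prod_{j=1}^m\|f_j\|_{\ell^{r_j}(\Z^{n_j})}.
\end{equation*}
In particular, this bound holds for the sum over $a+p\Z^n$, for every prime $p\nmid h(a)$.
\end{corollary}
\begin{proof}
Consider the set of complex points at which surjectivity or~\eqref{ineq:simple} fails. It is Zariski closed, because ranks are lower semicontinuous and Grassmannians are projective. It is defined over $\Q$ and omits $a$. Choose $h$ vanishing on it with $h(a)\neq0$, and put $X=\{x\in\R^n:h(x)\neq0\}$.

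The rank conditions hold on $X$, so~\eqref{ineq:dim} holds. A tangent space of a critical linear piece gives equality in the rank conditions, so such a piece would have dimension $n$. Hence~\eqref{ineq:saving} holds.

Normalize $\|f_j\|_{\ell^{r_j}}=1$. For $i\geq0$, the set where $2^{-i-1}<|f_j|\leq2^{-i}$ has at most $2^{(i+1)r_j}$ points. Apply~\eqref{ineq:saving} to each choice of one such set for every $j$. The resulting geometric series converge, since $r_j(1-\eta)c_j<1$.
\end{proof}

\begin{example}[A nonlinear map forces a saving]
On $X=\{(x,y,z)\in\R^3:z\neq0\}$, take $c_j=3/8$ and the four maps
\begin{equation*}
(y,z),\qquad(x,z),\qquad(x,y),\qquad(x-z,\;y-z^2).
\end{equation*}
Their kernels are spanned by $\partial_x$, $\partial_y$, $\partial_z$ and $\xi=\partial_x+2z\partial_y+\partial_z$. Any three of these are independent on $X$, which gives~\eqref{ineq:simple}. In a linear piece of full dimension, the span of any two kernels is integrable. Here $[\partial_z,\xi]=2\partial_y$ is not in the span of $\partial_z$ and $\xi$. So the weight $3/8$ can be lowered. If the last map is replaced by $(x-z,y-z)$, cubes show that it cannot.
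\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:ES}]
Apply Theorem~\ref{thm:main} with $X=V$, the three projections $P_j$, and $c_j=2/3$. Finiteness of fibers gives $\dim W\leq\dim P_i(W)+\dim P_j(W)$ for $i\neq j$. Averaging over the three pairs gives~\eqref{ineq:dim}. If~\eqref{ineq:saving} holds, we obtain (i).

Otherwise $V$ contains a critical linear piece. Each map $(L_i,L_j)$ with $i\neq j$ is injective, again by finiteness of fibers, so $k\leq k_i+k_j$. Criticality forces equality for all three pairs. Thus each $k_j=k/2$, and each $(L_i,L_j)$ is an isomorphism. After a translation and linear changes of variables, $L_1,L_2,L_3$ become $s$, $t$ and $s+t$, with $s,t\in\R^{k/2}$. Restricting $s$ and $t$ to a common line gives (ii).

Finally, (ii) excludes (i). Take $A_j$ to be the image under $\gamma_j$ of a short arithmetic progression with $N$ terms, centered at $0$. Then $V$ contains $\gtrsim N^2$ points of $A_1\times A_2\times A_3$.
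\end{proof}

\end{document}
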